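\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem,parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vb}{\mathrm{vb}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\title{Virtual mod $p$ Betti numbers of arithmetic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
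This article solves the mod $p$ virtual Betti number problem, in all degrees, for closed arithmetic locally symmetric manifolds of noncompact type. For every prime $p$ and every degree strictly between zero and the dimension, such a manifold has finite covers whose mod $p$ Betti number in that degree is arbitrarily large. We prove the same for noncompact congruence manifolds up to their cohomological dimension, and for all closed hyperbolic manifolds of odd dimension. The proof combines a patching argument, the detection of Borel classes in finite congruence quotients, and the $p$-adic continuity of Lefschetz numbers.
\end{abstract}

\section{Introduction}

The virtual Betti number problem asks how large the cohomology of a locally symmetric manifold can become, in a given degree, on passing to finite covers. For hyperbolic $3$-manifolds it was settled by Agol \cite{agol-haken}. For a compact arithmetic quotient of a simple Lie group, Borel \cite{borel76}, Agol \cite{agol} and Venkataramana \cite{venky} showed that the rational Betti numbers of the covers are unbounded in any degree where some cover has a class not represented by an invariant form. Such classes exist in special families; see, for example, \cite{MR}. In many degrees, however, they cannot exist. They are excluded below the real rank \cite{BW}, \cite{BaS}. For Clozel's ball quotients attached to division algebras of prime degree, they are excluded at every congruence level in every degree but the middle one \cite{clozel}. This article studies the problem with coefficients in $\F_p$, and shows that none of these restrictions persists.

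Let $\sG$ be a simply connected, absolutely almost simple group over a number field $F$. Suppose that $G=\sG(F\otimes_{\Q}\R)$ is noncompact. Let $K$ be a maximal compact subgroup of $G$, and set
\[
X=G/K,\qquad d=\dim X,\qquad \delta=\rk G-\rk K,\qquad \nu=d-\rk_F\sG,
\]
where $\rk G$ and $\rk K$ are absolute ranks. A torsion-free arithmetic subgroup $\Gamma\subseteq\sG(F)$ has cohomological dimension $\nu$. The manifold $\Gamma\backslash X$ is orientable, and it is closed exactly when $\sG$ is anisotropic. Fix a prime $p$ and write
\[
b_i(\Gamma)=\dim H_i(\Gamma,\F_p),\qquad \vb_i(\Gamma)=\sup_{\Lambda}b_i(\Lambda),
\]
where $\Lambda$ runs over the congruence subgroups of $\Gamma$ (Section~\ref{conventions}). The number $\vb_i(\Gamma)$ is finite for trivial reasons if $i=0$, $i=d$ or $i>\nu$. In degree one there is a well-known consequence of strong approximation \cite[Window 9]{LS}; compare \cite{SW} for $3$-manifolds.

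\begin{theorem}[Lubotzky]\label{lubotzky}
A finitely generated linear group in characteristic zero that is not virtually solvable has finite index subgroups with arbitrarily large $b_1$.
\end{theorem}

The results in higher degrees known to us concern special families. They include the stable homology of congruence subgroups of $\SL_n$ \cite{calegari}, and Stover's nonvanishing theorems for ball quotients of simplest type at large primes \cite{stover}, which come from rational classes. Bergeron and Venkatesh \cite{BV} produce abundant torsion when $\delta=1$, but for nontrivial coefficient systems and without control of the primes that occur.

Theorem~\ref{lubotzky} rests on the fact that inflation from a finite quotient is injective on $H^1$. This fails in higher degrees, so the cohomology of congruence quotients gives no direct lower bound. We argue instead by contradiction. Our basic tool says that a bound on a single Betti number breaks the whole equivariant chain complex into two pieces.

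\begin{proposition}\label{splitting}
Suppose that $\vb_i(\Gamma)<\infty$. There is an integer $w\geq1$ with the following property. Let $\Lambda$ be a congruence subgroup of $\Gamma$, let $P$ be a congruence quotient of $\Lambda$ that is a $p$-group, let $m\geq1$, and put $R=(\Z/p^m)[P]$. Then $\Lambda$ has a subgroup $\Lambda'$ of finite index congruent to $w$ modulo $p^m$ for which there is an $R$-linear homotopy equivalence
\[
C_*(\Lambda',R)\simeq A\oplus A'.
\]
Here $A$ and $A'$ are bounded complexes of finite free $R$-modules, concentrated in degrees $\leq i$ and $\geq i$ respectively.
\end{proposition}

Section~\ref{sec-split} proves this statement. It remains to show that no such splitting exists. When $\Gamma\backslash X$ is closed and $\delta>0$, we find a nonzero cup product with a congruence class that crosses degree $i$ (Section~\ref{sec-cong}). When it is closed and $\delta=0$, we compute the Lefschetz numbers of Hecke operators composed with the projection onto $A$ (Section~\ref{sec-lef}). The cusps are treated in Section~\ref{sec-cusp}. The outcome is the following theorem. It and the two results after it are proved in Section~\ref{sec-main}.

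\begin{theorem}\label{main}
Let $\Gamma\subseteq\sG(F)$ be a torsion-free arithmetic subgroup, and let $p$ be any prime.
\begin{enumerate}[label=(\roman*)]
\item If $\sG$ is anisotropic, then $\vb_i(\Gamma)=\infty$ for $0<i<d$.
\item If $\sG$ is isotropic and $\Gamma$ is a congruence subgroup of $\sG(F)$, then $\vb_i(\Gamma)=\infty$ for $0<i\leq\nu$.
\end{enumerate}
\end{theorem}

Both ranges of degrees are best possible.

\begin{corollary}\label{closed}
Let $Y$ be a closed arithmetic locally symmetric manifold of noncompact type, and let $0<i<\dim Y$. For every prime $p$, the dimension of $H_i(Y',\F_p)$ is unbounded as $Y'$ runs over the connected finite covers of $Y$. If $Y$ is irreducible and $i$ is less than its real rank, then the torsion subgroup of $H_i(Y',\Z)\oplus H_{i-1}(Y',\Z)$ has unbounded $p$-rank.
\end{corollary}

The argument for $\delta>0$ uses no Hecke operators, so it also applies to nonarithmetic manifolds.

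\begin{theorem}\label{hyperbolic}
Let $Y$ be a closed real hyperbolic manifold of dimension $d\geq3$. Suppose that $d$ is odd, or that $Y$ contains an immersed closed totally geodesic hypersurface. Then for every prime $p$ and every $0<i<d$, the dimension of $H_i(Y',\F_p)$ is unbounded over the connected finite covers $Y'$ of $Y$.
\end{theorem}

We do not treat the other nonarithmetic lattices, or noncongruence groups in part (ii) of Theorem~\ref{main}. Nor do we decide which of the two groups in Corollary~\ref{closed} carries the torsion.

\subsection{Notation and conventions}\label{conventions}

Put $\sH=\mathrm{Res}_{F/\Q}\sG$ and fix an embedding $\sH\subseteq\SL_N$ over $\Q$. In Sections~\ref{sec-split} and~\ref{sec-cong}, and in particular in Proposition~\ref{splitting}, the group $\Gamma$ may be any Zariski dense subgroup of $\sH(\Q)$ with a finite classifying space. Torsion-free arithmetic subgroups have both properties.

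Choose $s\geq1$ with $\Gamma\subseteq\SL_N(\Z[1/s])$. For arithmetic $\Gamma$ we choose the embedding so that $s=1$. For $L$ prime to $s$, let $\Gamma(L)$ be the kernel of reduction modulo $L$. A \emph{congruence subgroup of $\Gamma$} is a subgroup $\Lambda\subseteq\Gamma$ that contains some $\Gamma(L)$. A \emph{congruence quotient} of $\Lambda$ is a quotient whose kernel contains some $\Gamma(L)$. If $\Gamma$ is a congruence subgroup of $\sG(F)$ in the usual sense, then so is every such $\Lambda$.

Let $C_*$ be the cellular chain complex of the universal cover of a finite classifying space of $\Gamma$. For a right $\Lambda$-module $V$ we write $C_*(\Lambda,V)=V\otimes_{\Z\Lambda}C_*$. Elements of free left modules are row vectors, and matrices act on the right.

\section{Splitting of the chain complex}\label{sec-split}

The purpose of this section is to prove Proposition~\ref{splitting}. We use auxiliary primes and a limit of complexes in the manner of Taylor--Wiles \cite{TW} and Calegari--Geraghty \cite{CG}. No Galois representations are involved. The bound on $b_i$ supplies the finiteness needed to pass to the limit.

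\subsection{Auxiliary levels}

We need strong approximation in the following form \cite{MVW}, \cite[\S5]{nori}: a finitely generated Zariski dense subgroup of $\sH(\Q)$ surjects onto $\sH(\F_\ell)$ for all but finitely many primes $\ell$. Let $W$ be the absolute Weyl group of $\sH$.

\begin{lemma}\label{levels}
Let $\Lambda$ be a congruence subgroup of $\Gamma$, let $\Lambda\to P$ be a congruence quotient, and let $k,n\geq1$. There is a congruence subgroup $\Lambda_n\subseteq\Lambda$ with $[\Lambda:\Lambda_n]\equiv|W|^k\pmod{p^n}$, together with a congruence quotient
\[
\Lambda_n\to P\times(\Z/p^n)^k
\]
whose first component is the restriction of the given map.
\end{lemma}

\begin{proof}
Let $\Lambda^0$ be the kernel of $\Lambda\to P$. Infinitely many primes $\ell\equiv1\pmod{p^n}$ are such that $\sH$ has split semisimple reduction at $\ell$. Choose such primes $\ell_1,\dots,\ell_k$ successively so that $\Lambda^0\cap\Gamma(\ell_1\cdots\ell_{a-1})$ surjects onto $\sH(\F_{\ell_a})$. Then $\Lambda$ surjects onto $P\times\prod_a\sH(\F_{\ell_a})$.

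Let $\Lambda_n$ be the preimage of $P\times\prod_aB_a$, where $B_a$ is a Borel subgroup of $\sH(\F_{\ell_a})$. By the Bruhat decomposition, $B_a$ has index $\sum_{\sigma\in W}\ell_a^{\,l(\sigma)}\equiv|W|\pmod{p^n}$. Moreover $B_a$ surjects onto $\F_{\ell_a}^\times$, and hence onto $\Z/p^n$.
\end{proof}

\subsection{Complexes with a small middle term}

\begin{lemma}\label{algebra}
Let $R$ be a finite local ring with residue field $\F_p$, not necessarily commutative. Put $S=R[[t_1,\dots,t_k]]$ and $\bar S=\F_p[[t_1,\dots,t_k]]$. Let
\[
S^c\xrightarrow{\ \alpha\ }S^b\xrightarrow{\ \beta\ }S^{c'}
\]
be a complex of left modules with $k>2^b$. Suppose that its base change to $\bar S/(t_1^q,\dots,t_k^q)$ has middle homology of dimension at most $B$ over $\F_p$, for every power $q$ of $p$. Then $S^b=E\oplus E'$ with $E,E'$ free and $\im\alpha\subseteq E\subseteq\ker\beta$.
\end{lemma}

\begin{proof}
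Let $\mathcal F$ be the base change of the complex to $\bar S$.

\emph{Step 1: the fibre of $\mathcal F$ at every nonmaximal prime $\mathfrak p$ of $\bar S$ is exact in the middle.}
Choose $q>B$. Put $S'=\bar S^{\,q}=\F_p[[t_1^q,\dots,t_k^q]]$, the subring of $q$-th powers, and $\mathfrak p'=\mathfrak p\cap S'$. Then $\mathfrak p$ is the only prime over $\mathfrak p'$, and
\[
[\kappa(\mathfrak p):\kappa(\mathfrak p')]=[\kappa(\mathfrak p):\kappa(\mathfrak p)^q]=q^{\dim\bar S/\mathfrak p}>B.
\]
Regard $\mathcal F$ as a complex of finite free $S'$-modules. The middle homology of its closed fibre has dimension at most $B$. By semicontinuity, the same holds for its fibre at $\mathfrak p'$. The latter homology is an $\bar S_{\mathfrak p}$-module of finite length, so its dimension is divisible by $[\kappa(\mathfrak p):\kappa(\mathfrak p')]$. It is therefore zero.

It follows that $\mathcal F_{\mathfrak p}$ is exact in the middle and that the cokernel of its second map is free over $S'_{\mathfrak p'}$. This cokernel is thus zero or of maximal depth over the regular local ring $\bar S_{\mathfrak p}$. By the Auslander--Buchsbaum formula it is free over $\bar S_{\mathfrak p}$. Hence $\mathcal F_{\mathfrak p}$ stays exact in the middle after tensoring with $\kappa(\mathfrak p)$.

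\emph{Step 2: choice of coordinates.}
At each nonmaximal prime the ranks of $\alpha$ and $\beta$ add up to $b$. Neither exceeds its generic value, so $\alpha$ has the same rank $r$ at all these primes. The matrix $\wedge^r\alpha$ has rank one over the factorial ring $\bar S$. Its rows are therefore $\bar S$-multiples of a single row $u$, which is nonzero at every nonmaximal prime. Since $u$ has $\binom br<k$ entries, Krull's height theorem shows that one of them is a unit. We may assume that it is the entry belonging to the first $r$ columns. Write
\[
\alpha=(\alpha_1\ \ \alpha_2),\qquad \beta=\begin{pmatrix}\beta_1\\ \beta_2\end{pmatrix}
\]
according to $S^b=S^r\oplus S^{b-r}$. At every nonmaximal prime, $\alpha_1$ has rank $r$. At such a prime $\ker\beta=\im\alpha$ projects bijectively onto the first $r$ coordinates, so $\beta_2$ has rank $b-r$.

\emph{Step 3: construction of $E$.}
By Step 2, over $\bar S[1/t_j]$ the matrix $\alpha_1$ has a left inverse and $\beta_2$ has a right inverse. The kernel of $S\to\bar S$ is nilpotent, so there are matrices $\sigma,\tau$ over $S[1/t_j]$ with $\sigma\alpha_1=1$ and $\beta_2\tau=1$. Put $M_j=\sigma\alpha_2$. Multiplying $\alpha_1\beta_1+\alpha_2\beta_2=0$ on the left by $\sigma$ gives $\beta_1=-M_j\beta_2$. Substituting this and multiplying on the right by $\tau$ gives $\alpha_2=\alpha_1M_j$.

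The last identity shows that $M_1=M_2$ over $S[1/t_1t_2]$. This common matrix $M$ has entries in $S[1/t_1]\cap S[1/t_2]=S$. Thus $\alpha=\alpha_1(1\ \ M)$ and $(1\ \ M)\beta=0$ over $S$. Take for $E$ the row span of $(1\ \ M)$, and take $E'=0\oplus S^{b-r}$.
\end{proof}

\subsection{Patching and its consequences}

\begin{proof}[Proof of Proposition~\ref{splitting}]
Put $B=\vb_i(\Gamma)$, $k=2^B+1$ and $w=|W|^k$. Given $\Lambda$, $P$ and $m$, let $\Lambda_n$ be as in Lemma~\ref{levels}. Set
\[
\Delta_n=(\Z/p^n)^k,\qquad S_n=R[\Delta_n],\qquad S=\varprojlim S_n=R[[t_1,\dots,t_k]].
\]
The ring $S_n$ is local. Hence $C_*(\Lambda_n,S_n)$ is homotopy equivalent to a bounded complex $\mathcal F^{(n)}$ of finite free modules whose differentials vanish modulo the maximal ideal. Its term of degree $i$ has rank $b_i(\Lambda_n)\leq B$. After passing to a subsequence, this rank is a constant $b$. Choose bases, and let $\alpha_n$ and $\beta_n$ be the differentials into and out of $S_n^b$.

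For $a\leq n$, consider the left $S_a$-span of the rows of $\alpha_n$ and the right $S_a$-span of the columns of $\beta_n$. These are subsets of the finite set $S_a^b$. By a diagonal argument we may assume that, for each $a$, they have constant values $I_a$ and $J_a$ for large $n$. The maps $I_{a+1}\to I_a$ and $J_{a+1}\to J_a$ are surjective. Since $S$ is left and right noetherian, we can choose a matrix $\alpha$ whose rows generate $\varprojlim I_a$ and a matrix $\beta$ whose columns generate $\varprojlim J_a$. Then $\alpha\beta=0$.

Over any quotient ring of $S_a$, and for large $n$, we have $\im\alpha=\im\alpha_n$ and $\ker\beta=\ker\beta_n$. Apply this to
\[
\F_p[\Delta_a]=\bar S/(t_1^{p^a},\dots,t_k^{p^a}).
\]
By Shapiro's lemma, $\ker\beta/\im\alpha$ over this ring is $H_i(\ker(\Lambda_n\to\Delta_a),\F_p)$, which has dimension at most $B$. So Lemma~\ref{algebra} applies.

Finally, reduce the decomposition of that lemma to $S_0=R$. For large $n\geq m$, the term of degree $i$ of $R\otimes_{S_n}\mathcal F^{(n)}$ is a sum $E_0\oplus E_0'$ of free modules, where $E_0$ contains the boundaries and consists of cycles. Let $A'$ consist of $E_0$ and the higher terms, and let $A$ consist of $E_0'$ and the lower terms. The proposition holds with $\Lambda'=\Lambda_n$.
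\end{proof}

\begin{corollary}\label{consequences}
Keep the hypotheses and notation of Proposition~\ref{splitting}, and suppose that $i\geq1$.
\begin{enumerate}[label=(\roman*)]
\item Let $\omega\in H^a(\Lambda,\Z/p^m)$, and let $e\in H^D(\Lambda,\Z/p^m)$ be inflated from $P$. If $a<i<a+D$, then $w\,\omega\cup e=0$.
\item The complex $C_*(\Lambda,R)$ has an $R$-linear endomorphism $\pi$ that is zero in degrees $>i$ and acts as $w$ on $H_0(\Lambda,R)=\Z/p^m$.
\item Let $\Lambda_1$ be any subgroup of $\Lambda$, with image $P_1$ in $P$. For $j>i$, the image of $H^j(P_1,\Z/p^m)\to H^j(\Lambda_1,\Z/p^m)$ is killed by $w$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) We have $H^*(\Lambda',\Z/p^m)=\mathrm{Ext}_R^*(C_*(\Lambda',R),\Z/p^m)$. Up to sign, cup product with an inflated class is Yoneda composition with the corresponding element of $\mathrm{Ext}_R^*(\Z/p^m,\Z/p^m)$. So $H^*(\Lambda',\Z/p^m)$ is a direct sum of two graded subgroups stable under cup product with $e$, one in degrees $\leq i$ and the other in degrees $\geq i$. The restriction of $\omega$ lies in the first. Hence $\omega\cup e$ vanishes on $\Lambda'$, and the assertion follows by transfer.

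(ii) Compose the transfer $C_*(\Lambda,R)\to C_*(\Lambda',R)$, the maps to and from $A$, and the natural map back to $C_*(\Lambda,R)$. Since $H_0(A')=0$, the result acts on $H_0$ as $[\Lambda:\Lambda']$.

(iii) Let $f$ be a chain map from $C_*(\Lambda,R)$ to a free $R$-resolution of $\Z/p^m$ that induces the identity on $H_0$. For every $R$-module $V$, the map $f$ induces the inflation $H^j(P,V)\to H^j(\Lambda,V)$. Now $f\pi$ is homotopic to $wf$ and is zero in degree $j$. So $w$ kills this inflation map. Take $V$ coinduced from the trivial $P_1$-module $\Z/p^m$. By Shapiro's lemma, the map in (iii) factors through $H^j(P,V)\to H^j(\Lambda,V)$.
\end{proof}

\section{Borel classes and congruence classes}\label{sec-cong}

This section produces the cup products that contradict Corollary~\ref{consequences}(i). Call $x\in H^*(\Gamma,\Z_p)$ a \emph{congruence class} if, for every $m$, its reduction modulo $p^m$ is inflated from some congruence quotient of $\Gamma$. These classes form a $\Z_p$-subalgebra.

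Let $\rho:\sH\to\SL_M$ be an algebraic representation over a number field $E\subseteq\C$ containing $\sqrt{-1}$. Choose a multiple $s'$ of $p$ so that $\rho(\Gamma)\subseteq\SL_M(\mathcal O)$, where $\mathcal O=\mathcal O_E[1/s']$. Write $\SL(\mathcal O)=\bigcup_n\SL_n(\mathcal O)$. Let $\mathcal B\subseteq H^*(\Gamma,\Q)$ be the subalgebra generated by the images of all the resulting maps
\[
\rho^*:H^*(\SL(\mathcal O),\Q)\to H^*(\Gamma,\Q).
\]

\begin{proposition}\label{detect}
Every homogeneous element of $\mathcal B\otimes\Q_p$ is a scalar multiple of a congruence class.
\end{proposition}

That stable classes are congruence classes was shown, for norm one groups of division algebras and all but finitely many $p$, by Venkatesh over imaginary quadratic fields \cite[\S5]{venkatesh} and by Sahu over all number fields \cite[Proposition 1.2]{sahu}. The underlying method, which detects $K$-theory classes over finite fields by Chebotarev's theorem, is also that of \cite{AB} and \cite{CGZ}. We follow it. Allowing a scalar multiple lets us treat every $\Gamma$ and every $p$. The proof uses neither the simplicity of $\sG$ nor the Zariski density of $\Gamma$.

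\begin{proof}
We use two standard facts.
\begin{enumerate}[label=(\alph*)]
\item The space $B\SL(\mathcal O)^+$ is a simply connected $H$-space with homotopy groups $K_n(\mathcal O)$ for $n\geq2$. These are finitely generated, and finite for even $n$ \cite{borel74}, \cite{weibel}. By the Milnor--Moore theorem, a family of classes generates the algebra $H^*(\SL(\mathcal O),\Q_p)$ if, under the Hurewicz map, it spans the dual of $K_{2j-1}(\mathcal O)\otimes\Q_p$ for every $j\geq2$.
\item There are \'etale Chern class maps
\[
c_j:H_{2j-1}(\SL(\mathcal O),\Z)\to H^1_{\text{\'et}}(\mathcal O,\Z/p^m(j)),
\]
compatible in $m$, and defined naturally for all commutative $\Z[1/p]$-algebras in place of $\mathcal O$. For $j\geq2$ they induce an isomorphism $K_{2j-1}(\mathcal O)\otimes\Q_p\cong H^1_{\text{\'et}}(\mathcal O,\Q_p(j))$. This is due to Soul\'e \cite{soule79}, \cite{soule81}; for $p=2$ see also \cite{DF} and \cite[VI.8]{weibel}.
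\end{enumerate}

Let $\mathcal G$ be the \'etale fundamental group of $\mathcal O$, and let $\mathcal G_\infty$ be the kernel of the $p$-adic cyclotomic character. Fix a generator of $\Z_p(j)$. A class in $H^1(\mathcal G,\Z_p(j))$ restricts to a homomorphism $\mathcal G_\infty\to\Z_p$. Restriction is injective after inverting $p$, since $H^1(\mathcal G/\mathcal G_\infty,\Q_p(j))=0$. By (a) and (b), the functionals
\[
\phi_g:H_{2j-1}(\SL(\mathcal O),\Z)\to\Z_p,\qquad z\mapsto c_j(z)(g)\qquad(g\in\mathcal G_\infty,\ j\geq2)
\]
generate $H^*(\SL(\mathcal O),\Q_p)$. It suffices to treat $\rho^*\phi_g$.

Fix $m$. The group $H_{2j-1}(\Gamma,\Z)$ is finitely generated. So there is a finite quotient of $\mathcal G$ through which both the action on $\mu_{p^m}$ and all the classes $c_j(\rho_*z)$ modulo $p^m$ factor. By Chebotarev's theorem, infinitely many primes $v$ of $\mathcal O$ have a Frobenius element with the same image as $g$ in this quotient. For such $v$, evaluation at Frobenius identifies $H^1_{\text{\'et}}(\F_v,\Z/p^m(j))$ with $\Z/p^m$. By naturality, $\phi_g\rho_*$ modulo $p^m$ is the composite
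\[
H_{2j-1}(\Gamma,\Z)\to H_{2j-1}(Q,\Z)\to H_{2j-1}(\SL(\F_v),\Z)\xrightarrow{\,c_j\,}\Z/p^m,
\]
where $Q$ is the image of $\Gamma$ in $\SL_M(\F_v)$. As $\rho$ is algebraic, $Q$ is a congruence quotient for all but finitely many $v$.

Choose $x\in H^{2j-1}(\Gamma,\Z_p)$ inducing $\phi_g\rho_*$ on homology. By the universal coefficient theorem, $x$ modulo $p^m$ differs from a class inflated from $Q$ by an element of $\mathrm{Ext}(H_{2j-2}(\Gamma,\Z),\Z/p^m)$. This group is killed by the order $t$ of the torsion subgroup of $H_{2j-2}(\Gamma,\Z)$, which is independent of $m$. Hence $tx$ is a congruence class.
\end{proof}

\begin{corollary}\label{crossing}
Let $\omega\in H^a(\Gamma,\C)$, and let $\xi\in\mathcal B\otimes\C$ have degree $D$. If $\omega\cup\xi\neq0$, then $\vb_i(\Gamma)=\infty$ for $a<i<a+D$.
\end{corollary}

\begin{proof}
The product $H^a(\Gamma,\Q)\otimes\mathcal B^D\to H^{a+D}(\Gamma,\Q)$ is nonzero. By Proposition~\ref{detect} there are $\omega'\in H^a(\Gamma,\Z_p)$ and a congruence class $e$ of degree $D$ such that $\omega'\cup e$ has infinite order.

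Suppose that $\vb_i(\Gamma)<\infty$. Given $m$, choose a congruence quotient from which $e$ modulo $p^m$ is inflated. Let $P$ be a Sylow $p$-subgroup of it, and let $\Lambda$ be the preimage of $P$. By Corollary~\ref{consequences}(i), $w\,\omega'\cup e$ vanishes modulo $p^m$ on $\Lambda$. It then vanishes modulo $p^m$ on $\Gamma$, since $[\Gamma:\Lambda]$ is prime to $p$. Thus $w\,\omega'\cup e$ is divisible by every $p^m$ in the finitely generated $\Z_p$-module $H^{a+D}(\Gamma,\Z_p)$. This is a contradiction.
\end{proof}

We now identify some elements of $\mathcal B\otimes\C$. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. For $\rho$ as above and $j\geq2$, the formula
\begin{equation}\label{borelform}
(Z_1,\dots,Z_{2j-1})\mapsto\sum_{\sigma}\mathrm{sgn}(\sigma)\tr\big(\rho(Z_{\sigma(1)})\cdots\rho(Z_{\sigma(2j-1)})\big)\qquad(Z_a\in\mathfrak p)
\end{equation}
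defines a $G$-invariant form on $X$. We call the elements of the $\C$-algebra generated by these forms \emph{Borel forms}. For a suitable Hermitian structure on $\C^M$, the form \eqref{borelform} is pulled back from the corresponding invariant form on $\SL_M(\C)/\mathrm{SU}_M$. These forms are compatible as $M$ grows, and so define a class in $H^{2j-1}(\SL(\mathcal O),\C)$. Therefore the class of every Borel form lies in $\mathcal B\otimes\C$.

\section{Hecke operators and Lefschetz numbers}\label{sec-lef}

Here we treat the case with no Borel forms of positive degree. Throughout the section $\sG$ is anisotropic, $\delta=0$, and $\Gamma$ is torsion-free and arithmetic. The Cartan involution is then inner, so $d$ is even and all invariant forms on $X$ have even degree.

Put $\Lambda=\Gamma(p)$, and let $U$ be its closure in $\sH(\Q_p)$. This is an open pro-$p$ subgroup. Set
\[
\Omega=\Z_p[[U]]=\varprojlim_m(\Z/p^m)[\Lambda/\Gamma(p^m)],\qquad C=C_*(\Lambda,\Omega).
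\]

\subsection{Variation of the weight}

We use the following vanishing theorem. If $V$ is an irreducible algebraic representation of $\sH$ with regular highest weight, then $H_j(\Lambda,V)=0$ for $j\neq d/2$. See \cite{LiS}, together with Poincar\'e duality. The $p$-adic continuity of Lefschetz numbers used next is a familiar principle; compare \cite{urban} and \cite{kionke}.

\begin{lemma}\label{lefschetz}
Let $\phi$ be an $\Omega$-linear chain endomorphism of $C$ that is zero in degree $d/2$. Then its Lefschetz number on $H_*(\Lambda,\Q_p)$ is zero.
\end{lemma}

\begin{proof}
Choose bases of the terms of $C$. Let $\mu\in\Omega$ be the alternating sum, over all degrees, of the diagonal entries of $\phi$. We view $\mu$ as a $\Z_p$-valued measure on $U$. If $V$ is an algebraic representation over a finite extension of $\Q_p$, regarded as a right module with character $\chi$, then the Lefschetz number of $\phi$ on $H_*(\Lambda,V)$ is $\int\chi\,d\mu$.

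Let $V_n$ have highest weight $p^n$ times the sum of the positive roots. This weight is regular, so the character $\chi_n$ of $V_n$ satisfies $\int\chi_n\,d\mu=0$. Weyl's character and denominator formulas give
\[
\chi_n(g)=\prod_{\alpha>0}\ \sum_{a=-p^n}^{p^n}\alpha(g)^a,
\]
where the roots are evaluated at a conjugate of the semisimple part of $g$. For $g\in U$, each $x=\alpha(g)$ is congruent to $1$ modulo $p$ in $\bar\Z_p$. Hence
\[
\sum_{a=-p^n}^{p^n}x^a=1+(x+x^{-p^n})\prod_{r=0}^{n-1}\big(1+x^{p^r}+\dots+x^{(p-1)p^r}\big)\equiv1\pmod{p^n}.
\]
Thus $\int1\,d\mu\equiv0\pmod{p^n}$ for every $n$.
\end{proof}

\subsection{Isolating the invariant classes}

The next lemma is a standard density argument of the kind used in \cite{borel76}.

\begin{lemma}\label{hecke}
There is an $\Omega$-linear chain endomorphism of $C$ that acts on $H_*(\Lambda,\Q_p)$ as a nonzero multiple of an idempotent $\epsilon$, where $\epsilon$ is the identity in degree zero and is zero in odd degrees.
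\end{lemma}

\begin{proof}
By strong approximation, choose $\gamma\in\sH(\Q)\cap U$ with an eigenvalue that is not integral at some prime $\ell\neq p$. No positive power of $\gamma$ lies in the lattice $\Lambda$. So $\Theta=\langle\Lambda,\gamma\rangle$ has nondiscrete image in $\mathrm{Isom}(X)^0$. The Lie algebra of the closure of this image is a nonzero ideal, by Borel's density theorem. Since $\Lambda$ is irreducible, the image is dense.

Write $\Lambda\gamma\Lambda=\coprod_{a=1}^h\Lambda\gamma_a$. Let $D_*$ be a free $\Z\Theta$-resolution of $\Z$. The formula
\[
v\otimes x\mapsto\sum_av\gamma_a^{-1}\otimes\gamma_ax
\]
defines an $\Omega$-linear endomorphism of $\Omega\otimes_{\Z\Lambda}D_*$. Transport it to an endomorphism $T$ of $C$ by a $\Z\Lambda$-homotopy equivalence $D_*\simeq C_*$. On $H_*(\Lambda,\Q_p)$ it induces the usual Hecke operator. That operator is defined over $\Q$, and its transpose acts on harmonic forms by $\eta\mapsto\sum_a\gamma_a^*\eta$.

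On a common finite cover, the forms $\gamma_a^*\eta$ all have the same $L^2$-norm as $\eta$. So the operator has norm at most $h$, and its eigenvalue $h$ is semisimple. By strict convexity, an eigenform for $h$ is fixed by every $\gamma_a$. It is therefore $G$-invariant and has even degree. Let $\epsilon$ be the spectral projector for the eigenvalue $h$. A nonzero multiple of $\epsilon$ is a polynomial in $T$ with integer coefficients.
\end{proof}

\begin{proposition}\label{equalrank}
We have $\vb_i(\Gamma)=\infty$ for $0<i<d/2$.
\end{proposition}

\begin{proof}
Suppose not. Apply Corollary~\ref{consequences}(ii) with $P=\Lambda/\Gamma(p^m)$. As $m$ varies, the endomorphisms described there form an inverse system of nonempty finite sets. We obtain an endomorphism $\pi$ of $C$ that is zero in degrees $>i$ and acts as $w$ on $H_0(\Lambda,\Q_p)$.

For each $a\geq1$, a nonzero multiple of $(\epsilon\pi\epsilon)^a$ is induced by an endomorphism of $C$ that is zero in degree $d/2$. By Lemma~\ref{lefschetz} its Lefschetz number is zero. It vanishes on homology of odd degree, so its trace on $H_*(\Lambda,\Q_p)$ is zero. Therefore $\epsilon\pi\epsilon$ is nilpotent. But it acts as $w\neq0$ in degree zero.
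\end{proof}

\section{Classes from the cusps}\label{sec-cusp}

In this section $\sG$ is isotropic and $\Gamma$ is a torsion-free congruence subgroup of $\sG(F)$. Let $\sP=\sM\sN$ be a minimal $\Q$-parabolic subgroup of $\sH$, where $\sM$ is the centralizer of a maximal $\Q$-split torus. The unipotent radical $\sN$ accounts for the low degrees, and $\sM$ for the rest.

\begin{proposition}\label{unipotent}
We have $\vb_i(\Gamma)=\infty$ for $0<i<\dim\sN$.
\end{proposition}

\begin{proof}
Put $h=\dim\sN$, $\Lambda=\Gamma(p)$ and $\Lambda_1=\Lambda\cap\sN(\Q)$. The group $\Lambda_1$ is the fundamental group of a closed nilmanifold of dimension $h$, so $H^h(\Lambda_1,\Z/p^m)=\Z/p^m$. A finitely generated torsion-free nilpotent group has the same cohomology with coefficients in $\Z/p^m$ as its pro-$p$ completion. For $\Lambda_1$ this completion is its closure in $\sN(\Q_p)$. Hence a generator of $H^h(\Lambda_1,\Z/p^m)$ is inflated from the image of $\Lambda_1$ in $P=\Lambda/\Gamma(p^n)$, for large $n$. If $\vb_i(\Gamma)$ were finite, Corollary~\ref{consequences}(iii) would give $p^m\mid w$ for every $m$.
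\end{proof}

The second statement uses generalized modular symbols, as in \cite{ash}.

\begin{proposition}\label{levi}
Let $\Lambda_M\subseteq\Gamma$ be a congruence subgroup of $\sM(\Q)$ with $b_j(\Lambda_M)\neq0$. Then $\vb_{\nu-j}(\Gamma)=\infty$.
\end{proposition}

\begin{proof}
Choose $L$ so that the projection $\sP\to\sM$ maps $\Gamma(L)\cap\sP(\Q)$ into $\Lambda_M$. Put $\Lambda=\Lambda_M\Gamma(L)$. The projection then retracts $\Lambda\cap\sP(\Q)$ onto $\Lambda_M$.

Let $W_\Q$ be the relative Weyl group, which has at least two elements, and fix representatives $n_\sigma\in\sH(\Q)$ for $\sigma\in W_\Q$. Let $\mathrm{St}\subseteq\F_p[\sH(\Q)/\sP(\Q)]$ be the Steinberg module. It contains the apartment class
\[
z=\sum_{\sigma\in W_\Q}(-1)^{l(\sigma)}[n_\sigma\sP],
\]
which is fixed by $\sM(\Q)$. For $\Lambda'$ of finite index in $\Gamma$, Borel--Serre duality \cite{BoS} gives $H^{\nu-j}(\Lambda',\F_p)\cong H_j(\Lambda',\mathrm{St})$. No orientation character appears, because $G$ is connected.

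Given $t\geq1$, choose primes $\ell_1,\dots,\ell_t$ so large that $\sH$, $\sP$, $\sM$ and the $n_\sigma$ have good reduction, the points $n_\sigma\sP$ of the projective variety $\sH/\sP$ have distinct reductions, and $\Lambda$ surjects onto $\prod_a\sH(\F_{\ell_a})$. Let $\Lambda'\subseteq\Lambda$ be the preimage of $\prod_a\sM(\F_{\ell_a})$. It contains $\Lambda_M$. For each $u\in W_\Q^t$ with $u_1=1$, choose $g_u\in\Lambda$ reducing to $(n_{u_a})_a$. Then $g_u$ normalizes $\Lambda'$.

The chamber $g_un_\sigma\sP$ reduces to $(n_{u_a}n_\sigma\sP)_a$. These tuples are fixed by $\Lambda'$, and they are distinct for distinct pairs $(u,\sigma)$. So the chambers $g_un_\sigma\sP$ lie in distinct $\Lambda'$-orbits. Consider the maps
\[
\bigoplus_uH_j(g_u\Lambda_Mg_u^{-1},\F_p)\to H_j(\Lambda',\mathrm{St})\to\bigoplus_uH_j(\Lambda'\cap g_u\sP(\Q)g_u^{-1},\F_p).
\]
The first is defined by the vectors $g_uz$. The second is defined by projection to the orbits of the chambers $g_u\sP$, followed by Shapiro's lemma. The composite is the direct sum of the maps induced by inclusion, and each of these is injective because of the retraction. Hence $b_{\nu-j}(\Lambda')\geq|W_\Q|^{t-1}$.
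\end{proof}

\section{Unboundedness of the Betti numbers}\label{sec-main}

We can now deduce the results stated in the introduction.

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{closed}}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) Suppose first that $\delta=0$. Proposition~\ref{equalrank} and Poincar\'e duality cover all $i\neq d/2$. In the middle degree, the rational Betti numbers of the groups $\Gamma(p^n)$ already grow linearly with the index \cite{DW}.

Suppose next that $\delta>0$. By Lemma~\ref{volume}, the volume form of $X$ is a product $\xi\wedge\omega_1\wedge\dots\wedge\omega_r$, where $\xi$ is a Borel form of degree $D$ and the $\omega_t$ are invariant forms of degree less than $D$. Let $a_t$ be the degree of $\omega_1\wedge\dots\wedge\omega_t$, so that $a_0=0$ and $a_r+D=d$. Given $0<i<d$, take the largest $t$ with $a_t<i$. If $t=r$, then $i<d=a_t+D$. Otherwise $i\leq a_{t+1}<a_t+D$. The class of $\omega_1\wedge\dots\wedge\omega_t\wedge\xi$ is nonzero, since it divides the volume class of the closed manifold $\Gamma\backslash X$. Corollary~\ref{crossing} gives $\vb_i(\Gamma)=\infty$.

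(ii) By Propositions~\ref{unipotent} and~\ref{levi}, it suffices to find, for each $0\leq j\leq\nu-\dim\sN$, a congruence subgroup $\Lambda_M\subseteq\Gamma$ of $\sM(\Q)$ with $b_j(\Lambda_M)\neq0$.

The derived group $\sM'$ of $\sM$ is simply connected and anisotropic. It is the direct product of its $\Q$-almost simple factors $\sM_a$. Let $d_a$ be the dimension of the symmetric space of $\sM_a(\R)$. Let $\mathsf Z$ be the connected centre of $\sM$, and let $d_0$ be the rank of the free abelian group $\Gamma_Z=\Gamma\cap\mathsf Z(\Q)$. The horospherical decomposition of $X$ gives $d_0+\sum_ad_a=\nu-\dim\sN$. So we can write $j=j_0+\sum_aj_a$ with $0\leq j_0\leq d_0$ and $0\leq j_a\leq d_a$.

There is a congruence subgroup $\Lambda_a\subseteq\Gamma\cap\sM_a(\Q)$ with $b_{j_a}(\Lambda_a)\neq0$. This is clear if $j_a\in\{0,d_a\}$, and follows from (i) otherwise. Put $\Lambda_M=\Gamma_Z\prod_a\Lambda_a$. The product is direct, since the multiplication map has finite kernel and its factors are torsion-free. The K\"unneth formula gives $b_j(\Lambda_M)\neq0$.

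It remains to see that $\Lambda_M$ is a congruence subgroup. Choose $L_0$ with $\Gamma(L_0)\cap\sM'(\Q)\subseteq\prod_a\Lambda_a$. The image of $\Gamma(L_0)\cap\mathsf Z(\Q)$ in the torus $\sM/\sM'$ is arithmetic. Every arithmetic subgroup of a torus is a congruence subgroup, by Chevalley's theorem \cite{chevalley}. So for a suitable multiple $L$ of $L_0$, each element of $\Gamma(L)\cap\sM(\Q)$ is the product of an element of $\Gamma(L_0)\cap\mathsf Z(\Q)$ and an element of $\Gamma(L_0)\cap\sM'(\Q)$. It therefore lies in $\Lambda_M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{closed}]
A finite cover of $Y$ is a product of manifolds $\Gamma_a\backslash X_a$ as in Theorem~\ref{main}(i), of dimensions $d_a\geq2$. We can write $i=\sum_ai_a$ with $0\leq i_a\leq d_a$ for all $a$, and with $0<i_a<d_a$ for at least one $a$. The first assertion follows from the theorem and the K\"unneth formula. Under the hypotheses of the second, $H^i(Y',\R)$ consists of invariant forms \cite[VII.4]{BW}, so its dimension is bounded. The assertion then follows from the universal coefficient theorem.
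\end{proof}

\subsection{Proof of Theorem~\ref{hyperbolic}}

For $d=3$ the statement follows from Theorem~\ref{lubotzky} and duality, so let $d\geq4$. By local rigidity, the adjoint trace field $F\subseteq\R$ of $Y$ is a number field. By Vinberg's theorem \cite{vinberg}, a finite index subgroup of $\pi_1(Y)$ lies in $\sG^{\mathrm{ad}}(F)$, where $\sG$ is an $F$-form of $\mathrm{Spin}(d,1)$. The cokernel of $\sG(F)\to\sG^{\mathrm{ad}}(F)$ is abelian of finite exponent. With Selberg's lemma, this shows that a further subgroup $\Gamma$ of finite index lifts to $\sG(F)$. It is Zariski dense in $\sH=\mathrm{Res}_{F/\Q}\sG$ because $F$ is its trace field \cite[\S5]{PR}. So Sections~\ref{sec-split} and~\ref{sec-cong} apply to $\Gamma$.

Representations of $\mathrm{Spin}(d,1)$ give representations of $\sH$ over number fields. Hence the Borel forms on $\mathbb H^d$ have classes in $\mathcal B\otimes\C$. If $d$ is odd, the volume form is a Borel form by Lemma~\ref{volume}. Corollary~\ref{crossing} with $\omega=1$ proves the theorem in this case.

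Now let $d$ be even. The hypersurface gives a subgroup $\Gamma_1\subseteq\Gamma$ that is a cocompact lattice in a conjugate of $\mathrm{Spin}(d-1,1)$. Its Zariski closure in $\sG$ is an $F$-form $\sG_1$ of that group. Apply Proposition~\ref{detect} to $\Gamma_1\subseteq(\mathrm{Res}_{F/\Q}\sG_1)(\Q)$ and the volume form of $\mathbb H^{d-1}$. We obtain a congruence class $e\in H^{d-1}(\Gamma_1,\Z_p)$ of infinite order.

Suppose that $\vb_i(\Gamma)<\infty$ for some $0<i<d-1$. Given $m$, choose $L$ so that $e$ modulo $p^m$ is inflated from the image $Q_1$ of $\Gamma_1$ in $Q=\Gamma/\Gamma(L)$. Choose Sylow $p$-subgroups $P_1\subseteq Q_1$ and $P\subseteq Q$ with $P_1\subseteq P$. Let $\Lambda_1\subseteq\Gamma_1$ and $\Lambda\subseteq\Gamma$ be their preimages. By Corollary~\ref{consequences}(iii), $we$ vanishes modulo $p^m$ on $\Lambda_1$, and hence on $\Gamma_1$. As $m$ is arbitrary, $we=0$, a contradiction. The remaining degree $d-1$ is dual to degree one. \hfill$\square$

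\appendix
\section{Factorization of the volume form}

This appendix extracts what we need from the classical description of invariant forms on symmetric spaces.

\begin{lemma}\label{volume}
If $\delta>0$, the volume form of $X$ is a product $\xi\wedge\omega_1\wedge\dots\wedge\omega_r$, where $\xi$ is a Borel form and the $\omega_t$ are invariant forms of degree less than $\deg\xi$. On a real hyperbolic space of odd dimension at least three, the volume form is itself a Borel form.
\end{lemma}

\begin{proof}
Consider one noncompact simple factor of $G$, with Cartan involution $\theta$ and compact dual $G_u/K$. Its algebra of invariant forms is $H^*(G_u/K,\C)$. The polynomials $\tr\rho(Z)^j$ span the invariant polynomials on $\mathfrak g_\C$. By transgression, the expressions \eqref{borelform}, read on all of $\mathfrak g_\C$, span the primitive classes of $G_u$.

Up to nonzero scalars, restricting a bi-invariant form to $\mathfrak p$ amounts to pulling it back by the map $G_u/K\to G_u$, $gK\mapsto g\theta(g)^{-1}$. Pulling back further to $G_u$ sends a primitive class $x$ to $x-\theta^*x$. So the product of a homogeneous basis of the primitive classes with $\theta^*x=-x$ gives a nonzero Borel form $\xi_0$. By Cartan's theorem, $H^*(G_u/K,\C)$ is the tensor product of the exterior algebra on these classes with the algebra of characteristic classes of $K$. The rings are listed in \cite[Chapter XI]{GHV} and \cite{takeuchi}. We obtain the following factorizations of the volume form.

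\begin{center}
\begin{tabular}{lll}
Factor, up to isogeny & $\deg\xi_0$ & Remaining factors\\ \hline
complex simple group $L$ & $\dim_\C L$ & none\\
$\SL_n(\R)$, $n\geq3$ odd & $5+9+\dots+(2n-1)$ & none\\
$\SL_n(\R)$, $n\geq4$ even & $5+9+\dots+(2n-3)$ & one, of degree $n$\\
$\SL_{n/2}(\mathbb H)$, $n\geq4$ even & $5+9+\dots+(2n-3)$ & none\\
$\mathrm{SO}(2a+1,2b+1)$, $a+b\geq3$ & $2a+2b+1$ & $ab$, of degree $4$\\
$E_{6(6)}$ & $9+17$ & one, of degree $16$\\
$E_{6(-26)}$ & $9+17$ & none
\end{tabular}
\end{center}

In the orthogonal case the remaining factors are copies of the first Pontryagin form of a tautological bundle. The table lists all simple groups with $\delta>0$. It proves the last assertion, since $\mathrm{Spin}(3,1)=\SL_2(\C)$ and $\mathrm{Spin}(5,1)=\SL_2(\mathbb H)$.

If $F$ has a complex place, let $\xi$ be the product of the volume forms at the complex places, and let the $\omega_t$ be the volume forms at the real places. Then $\deg\omega_t<\dim\sG\leq\deg\xi$.

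If $F$ is totally real, then $\sG$ has type $A$, $D$ or $E_6$, and all factors of $G$ have the same absolute type. Let $\xi$ be the product of the forms $\xi_0$ over the factors with $\delta>0$. By the table, $\deg\xi\geq5$, and $\deg\xi$ exceeds the degree of every remaining factor listed for that absolute type. The noncompact real forms of these types with $\delta=0$ are the following.
\begin{itemize}
\item The Hermitian groups $\mathrm{SU}(a,b)$, $\mathrm{SO}^*(2n)$ and $E_{6(-14)}$, whose volume form is a power of the K\"ahler form.
\item The groups $\mathrm{SO}(2a,2b)$, whose volume form is a multiple of the $ab$-th power of the first Pontryagin form of a tautological bundle.
\item The group $E_{6(2)}$, whose volume form is a multiple of a power of the quaternionic $4$-form.
\end{itemize}
These contribute only factors of degree at most $4$.
\end{proof}

\end{document}
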